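\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Mo}{\mathsf{M}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Top}{\mathit{Top}}

\begin{document}

\title{Exotic non-leaves in every codimension}
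\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $q\geq 2$ and every sufficiently large $n$ we construct a $C^\infty$ codimension two foliation of a closed $(n+2)$--manifold with a leaf that has a continuum of smoothings, none of them diffeomorphic to a leaf of a $C^{1,0}$ foliation of codimension at most $q$ on a compact manifold. Thus exotic nonleaves, which had been found in codimension one, exist in all codimensions, and a change of smooth structure can raise the codimension needed to realize a manifold from two to beyond any prescribed bound.

The proof rests on a criterion for nonleaves in terms of Steenrod powers and Pontryagin classes modulo a prime.
\end{abstract}

\maketitle

\section*{Introduction}

Which manifolds occur as leaves of foliations of compact manifolds? This question of J.~Sondow \cite{Sondow} can be read up to homeomorphism or up to diffeomorphism. C.~Meni\~no Cot\'on and P.~Schweitzer \cite{MS1,MS2} discovered that in codimension one the two readings have different answers. They found smooth $4$--manifolds, named {\em exotic nonleaves} in \cite{MS2}, which are homeomorphic to leaves of codimension one foliations and are not diffeomorphic to any such leaf.

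Their argument combines gauge theory with the structure theory of open saturated sets, and the latter is special to codimension one. Here we show, by a different method, that exotic nonleaves exist in every codimension.

\medskip

\noindent{\bf Historical background.} Every open surface is a leaf in codimension one, by work of J.~Cantwell and L.~Conlon \cite{CC}. The first nonleaves were $3$--manifolds, found by \'E.~Ghys \cite{Ghys} and by T.~Inaba, T.~Nishimori, M.~Takamura and N.~Tsuchiya \cite{INTT}. O.~Attie and S.~Hurder \cite{AH} gave simply connected examples and examples that are homotopy equivalent to leaves; see also \cite{SS}. All these results concern codimension one, and some nonleaves of $C^2$ codimension one foliations are known to be leaves in codimension two \cite{Menino}. In arbitrary codimension there are Riemannian metrics that are not quasi-isometric to leaves \cite{AH,Zeghib}, but this puts no restriction on the underlying manifold. Whether every smooth open manifold is diffeomorphic to a leaf in codimension two or higher is recorded as an open problem in \cite{Schweitzer}.

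Our main theorem gives a negative answer in each fixed codimension, by means of manifolds for which the smooth structure is the only obstruction.

\begin{thmA}\label{t:main}
For every $q\geq 2$ there is an integer $n(q)$ with the following property. For each $n\geq n(q)$, some $C^\infty$ codimension two foliation of a closed $(n+2)$--manifold has a leaf that admits a continuum of pairwise non--diffeomorphic smoothings, none of which is diffeomorphic to a leaf of a $C^{1,0}$ foliation of codimension at most $q$ on a compact manifold.
\end{thmA}

As in \cite{MS2}, a foliation of a smooth manifold is $C^{1,0}$ when its leaves are $C^1$ and tangent to a continuous plane field. A leaf in codimension two is a leaf in every higher codimension, since the ambient manifold can be multiplied by a torus. So these smoothings are exotic nonleaves in all the codimensions $2,\dots,q$ at once. There is also a version for compact leaves.

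\begin{thmA}\label{t:compact}
Let $q\geq2$ and $n\geq n(q)$. There are a $C^\infty$ codimension two foliation of a closed $(n+2)$--manifold, compact leaves $L_1,L_2,\dots$ of it, and smooth manifolds $L_i'$ homeomorphic to $L_i$ with the following property. Given any $C^{1,0}$ foliation of codimension at most $q$ on a compact manifold, $L_i'$ is diffeomorphic to one of its leaves for only finitely many $i$.
\end{thmA}

The dimensions are very large, and we do not obtain a single manifold that serves for all $q$; see Remark~\ref{r:limits}.

The only property of a leaf that we use is that its tangent bundle extends to the ambient manifold $M$. Let $u,v$ be characteristic classes modulo a prime $p$, and consider solutions $x$ of the equation $ux=\lambda vx$, with $\lambda$ in the algebraic closure of $\F_p$. Since $M$ is compact, for almost all $\lambda$ every solution on $M$ moves in a family with $\lambda$, and this forces $vx^2=0$. We prove that $d$ simultaneous equations of this kind force a similar vanishing for the Steenrod powers of $x$, strong enough to be felt on submanifolds of codimension less than $d$. A manifold on which the vanishing fails for a Zariski dense set of parameters is therefore a nonleaf. J.~Milnor \cite{Milnor} showed that Pontryagin classes modulo suitable primes depend on the smooth structure. We use this freedom to write the multiplication of larger and larger finite fields into the smooth structures of the finite abelian coverings of one closed manifold.

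Some of the ingredients have close precedents. A.~Kawauchi \cite{Kawauchi} and F.~Ding, S.~Wang and J.~Yao \cite{DWY} obstructed codimension one embeddings of all manifolds of a given dimension into a single closed manifold, the latter by using generic cup products. Our use of generic freeness over a $d$--dimensional parameter space was suggested by S.~Oppermann's lower bounds for representation dimension \cite{Oppermann}. The leaf is realized by nested rotations, in the spirit of \cite{AK} and \cite{CH}.

Sections 1 and 2 contain the criterion for nonleaves. Section 3 collects what we need about Pontryagin classes and smoothings, and Section 4 constructs the basic closed manifold. The nonleaves are defined in Section 5. In Section 6 we realize their underlying topological manifolds as leaves and finish the proofs of Theorems~\ref{t:main} and~\ref{t:compact}.

\section{Necessary conditions in higher codimension}\label{s:necessary}

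Throughout the paper $p\geq5$ is a prime and $\K$ is an algebraic closure of $\F_p$. Cohomology has coefficients in $\K$ unless others are indicated. We extend the Steenrod powers to $H^*_c(X)=H_c^*(X;\F_p)\otimes\K$ by the rule $P^j(ca)=c^pP^ja$ for $c\in\K$. The Cartan formula still holds, and $P^ra=a^p$ when $a$ has degree $2r$, but $P^0$ is no longer the identity.

\begin{definition}
A smooth $n$--manifold $W$, not necessarily connected, is {\em $q$--bounded} if there are a compact smooth manifold $M$ of dimension at most $n+q$, a real vector bundle $\xi$ over $M$ and a continuous map $f:W\to M$ such that $f^*\xi$ is stably isomorphic to $TW$.
\end{definition}

A leaf of a $C^{1,0}$ foliation of codimension at most $q$ on a compact manifold is $q$--bounded: take for $\xi$ the plane field of the foliation. The same is true of a countable disjoint union of leaves of that foliation.

In this section and the next we fix $d\geq1$ and characteristic classes
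$$u_i,v_i\in H^{m_i}(BO;\F_p),\qquad 1\leq i\leq d,$$
of positive even degrees $m_i$. We use the same letters for their values on a given bundle. Let $D(X)$ be the bounded below derived category of sheaves of $\K$--vector spaces on a manifold $X$ \cite{KS}. A class in $H^m(X)$ is a morphism $\K\to\K[m]$ in $D(X)$.

\begin{definition}\label{d:lambda}
Let $X$ be a manifold with a stable vector bundle and let $\lambda\in\K^d$. Choose distinguished triangles
$$Y_i\longrightarrow\K\xrightarrow{\ u_i-\lambda_iv_i\ }\K[m_i]\longrightarrow Y_i[1]$$
and put $Y_\lambda=Y_1\otimes\dots\otimes Y_d$. The first arrows give a morphism $Y_\lambda\to\K$, which up to isomorphism does not depend on the choices. A {\em $\lambda$--class} is an element of the image of $H^*_c(X;Y_\lambda)\to H^*_c(X)$.
\end{definition}

\begin{lemma}\label{l:formal}
\begin{enumerate}
\item If $X$ is compact and $u_ia_i=\lambda_iv_ia_i$ for each $i$, then $a_1\cdots a_d$ is a $\lambda$--class.
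\item Let $f:X\to M$ be a continuous map of manifolds without boundary, and give $X$ the bundle induced from $M$. If $f$ is proper, then $f^*$ preserves $\lambda$--classes. If $X$ and $M$ are oriented and $q=\dim M-\dim X$, then the Gysin map $f_!:H^j_c(X)\to H^{j+q}_c(M)$ preserves $\lambda$--classes, whether or not $f$ is proper.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), lift each $a_i$ to $H^*(X;Y_i)$ and multiply the lifts. In (2), the morphism $Y_\lambda\to\K$ on $X$ is the inverse image of the one on $M$, which gives the statement about $f^*$. The orientations identify $f^!\K$ with $\K[-q]$, so Verdier duality provides a morphism $Rf_!\K\to\K[q]$. By the projection formula it induces maps $H^j_c(X;f^{-1}Y)\to H_c^{j+q}(M;Y)$, which are natural in $Y\in D(M)$ and equal to $f_!$ for $Y=\K$ \cite[Chapters II, III]{KS}. Apply naturality to $Y_\lambda\to\K$.
\end{proof}

The goal of the section is the following restriction on compact manifolds.

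\begin{proposition}\label{p:vanishing}
Let $M$ be a closed smooth manifold with a vector bundle. There is a nonzero polynomial $g\in\K[t_1,\dots,t_d]$ such that, if $g(\lambda)\neq0$ and $x\in H^k(M)$ is a $\lambda$--class, then
$$(v_1\cdots v_d)^{p-1}\,P^jx=0\qquad\text{whenever } k-2j<d.$$
\end{proposition}

We recall Steenrod's construction for sheaves \cite{Epstein}, \cite[Section 2]{Lonergan}. For a complex of sheaves $Y$ on $M$, let $\St(Y)=Y^{\otimes p}$, with $\Z/p$ permuting the factors cyclically. This operation preserves quasi-isomorphisms. It therefore defines a (nonadditive) functor from $D(M)$ to the derived category of sheaves of $\K[\Z/p]$--modules, compatible with tensor products. A class $x\in H^k(M)$, viewed as a morphism $\K[-k]\to\K$, is sent to an element
$$\St(x)\in H^{pk}_{\Z/p}(M)=\bigoplus_l H^{pk-l}(M)\otimes H^l(\Z/p;\K).$$
For $2j\leq k$, its component with $l=(k-2j)(p-1)$ is $P^jx$ tensored with a generator of $H^l(\Z/p;\K)$.

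Next we put the complexes $Y_\lambda$ into a family. Let $\mathcal I$ be a flabby resolution of the constant sheaf $\K$ on $M$, let $\cA_i=\mathcal I[m_i]$, and represent $u_i,v_i$ by global cocycles $\bar u_i,\bar v_i$ of degree zero in $\cA_i$. With a formal variable $\theta$ of degree one and square zero, set
$$\cY_i=\K[t_i]\otimes(\K\oplus\theta\cA_i).$$
The differential is the sum of the one induced from $\cA_i$ and left multiplication by $\theta(\bar u_i-t_i\bar v_i)$. Then $\cY_i/(t_i-\lambda_i)$ represents $Y_i$. Let $\pi_i:\cY_i\to\K$ be the chain map given by $\theta\mapsto0$ and $t_i\mapsto\lambda_i$. The tensor product over $\K$,
$$\cY=\cY_1\otimes\dots\otimes\cY_d,$$
is a complex of sheaves of $\K[t_1,\dots,t_d]$--modules with free stalks, and setting $t=\lambda$ turns it into $Y_\lambda$.

\begin{lemma}\label{l:lifting}
There is a nonzero polynomial $g$ such that $H^*(M;\cY)\to H^*(M;Y_\lambda)$ is surjective whenever $g(\lambda)\neq0$.
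\end{lemma}

\begin{lemma}\label{l:koszul}
For each $i$ and $\lambda_i$ there are a bounded complex $\cE_i$ of $\K[\Z/p]$--modules, with cohomology only in degree $p-1$, and an equivariant chain map $\cE_i\to\K$ such that
$$v_i^{p-1}\St(\pi_i):\St(\cY_i)\to\K[(p-1)m_i]$$
factors, in the equivariant derived category, through the induced morphism of constant complexes $\cE_i[(p-1)m_i]\to\K[(p-1)m_i]$.
\end{lemma}

We first deduce the proposition from these two lemmas.

\begin{proof}[Proof of Proposition~\ref{p:vanishing}]
Take $g$ from Lemma~\ref{l:lifting}. Then $x=(\pi_1\otimes\dots\otimes\pi_d)\circ\tilde x$ for some $\tilde x:\K[-k]\to\cY$, and hence
$$\St(x)=\bigl(\St(\pi_1)\otimes\dots\otimes\St(\pi_d)\bigr)\circ\St(\tilde x).$$
Put $\cE=\cE_1\otimes\dots\otimes\cE_d$. By Lemma~\ref{l:koszul}, the class $(v_1\cdots v_d)^{p-1}\St(x)$ lies in the image of $H^*_{\Z/p}(M;\cE)\to H^*_{\Z/p}(M;\K)$. Since $\cE\to\K$ is a map of constant complexes, the K\"unneth formula identifies this homomorphism with the tensor product of the identity of $H^*(M)$ and the map $H^*(\Z/p;\cE)\to H^*(\Z/p;\K)$.

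The cohomology of $\cE$ is concentrated in degree $d(p-1)$, so $H^l(\Z/p;\cE)=0$ for $l<d(p-1)$. Thus the components of $(v_1\cdots v_d)^{p-1}\St(x)$ with $l<d(p-1)$ vanish. This is the assertion for $0\leq k-2j<d$, and for $2j>k$ we have $P^jx=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:lifting}]
Let $R=\K[t_1,\dots,t_d]$. The complex $\cY$ has a finite filtration whose quotients are quasi-isomorphic to shifts of the constant sheaf $R$. As $M$ is compact, $H=H^*(M;\cY)$ is a finitely generated $R$--module. Choose $g\neq0$ such that $H[1/g]$ is free over $R[1/g]$.

Suppose that $g(\lambda)\neq0$, and let $\mathfrak m$ be the maximal ideal of $\lambda$. Put $I_j=(t_1-\lambda_1,\dots,t_j-\lambda_j)$, and consider the exact sequences
$$0\longrightarrow\cY/I_{j-1}\cY\xrightarrow{\ t_j-\lambda_j\ }\cY/I_{j-1}\cY\longrightarrow\cY/I_j\cY\longrightarrow0 .$$
Multiplication by $t_j-\lambda_j$ is injective on $H_{\mathfrak m}/I_{j-1}H_{\mathfrak m}$, because $H_{\mathfrak m}$ is free. The long exact sequences, localized at $\mathfrak m$, therefore show by induction that $H^*(M;\cY/I_j\cY)_{\mathfrak m}=H_{\mathfrak m}/I_jH_{\mathfrak m}$. For $j=d$ this says that $H^*(M;Y_\lambda)=H/\mathfrak mH$.
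\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:koszul}]
We drop the index $i$, and write $t_1,\dots,t_p$ and $\theta_1,\dots,\theta_p$ for the variables in the $p$ factors of $\St(\cY)$. Let $\Lambda$ be the exterior algebra on $\theta_1,\dots,\theta_p$ modulo the ideal generated by $\sum\theta_l$. It is an exterior algebra on $p-1$ generators. Define $\cE=\K[t_1,\dots,t_p]\otimes\Lambda$, with $\Z/p$ permuting the indices, and with differential given by left multiplication by
$$\omega=-\sum_{l=1}^pt_l\theta_l=\sum_{l=1}^{p-1}(t_p-t_l)\theta_l .$$
This is the Koszul complex of a regular sequence of length $p-1$, so it has cohomology only in degree $p-1$. The substitution $\theta_l\mapsto0$, $t_l\mapsto\lambda$ is an equivariant chain map $\cE\to\K$.

Multiplying the $p$ factors in the graded commutative algebra $\cE\otimes\Sym\cA$ defines an equivariant map
$$\St(\cY)\longrightarrow\bigoplus_{j=0}^{p-1}\cE^j\otimes\Sym^j\cA .$$
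It is a chain map if the differential of the target is the sum of the one induced from $\cA$ and left multiplication by $\sum_l\theta_l(\bar u-t_l\bar v)=\omega\bar v$. Now multiply the $j$th summand by $\bar v^{\,p-1-j}$. The composite is an equivariant chain map
$$\St(\cY)\longrightarrow\cE\otimes\Sym^{p-1}\cA$$
into the ordinary tensor product of complexes. Followed by $\cE\to\K$, it is $\bar v^{\,p-1}\St(\pi)$.

Finally, $(p-1)!$ is invertible in $\K$, so $\Sym^{p-1}$ is a direct summand of the tensor power and preserves quasi-isomorphisms. Since $m$ is even, $\Sym^{p-1}\cA$ is quasi-isomorphic to $\K[(p-1)m]$, and $\bar v^{\,p-1}$ represents $v^{p-1}$.
\end{proof}

\section{A criterion for nonleaves in higher codimension}\label{s:criterion}

By a {\em torsion class} in $H^*_c(X)$ we mean a $\K$--linear combination of images of elements of finite order of $H^*_c(X;\Z)$. Torsion classes are preserved by $P^0$, by proper pullback and by multiplication by integral classes. On an oriented manifold without boundary, a torsion class of top degree is zero.

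\begin{definition}\label{d:essential}
Let $X$ be an oriented manifold without boundary, with a stable vector bundle. A $\lambda$--class $a\in H^{2r}_c(X)$ is {\em essential} if there is a multiple $w\in H^*(BO;\F_p)$ of $(v_1\cdots v_d)^{p-1}$ such that
\begin{enumerate}
\item $wa^p$ has top degree and $\int_Xwa^p\neq0$;
\item $wP^ja$ is a torsion class for every $j<r$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{t:criterion}
Let $W$ be an oriented smooth manifold without boundary, equipped with its tangent bundle. Suppose that $W$ has an essential $\lambda$--class for every $\lambda$ in a Zariski dense subset of $\K^d$. Then $W$ is not $(d-1)$--bounded. In particular, $W$ is not diffeomorphic to a leaf of a $C^{1,0}$ foliation of codimension less than $d$ on a compact manifold.
\end{theorem}

\begin{proof}
Suppose that $TW$ is stably induced by $f:W\to M$, where $M$ is compact and $q=\dim M-\dim W<d$. Replacing $M$ by its double if it has boundary, we may assume that $M$ is closed. We may also assume that $M$ is oriented. Indeed, we can pass to its orientation covering and to the induced double covering of $W$, on which essential classes pull back to essential classes because $p$ is odd.

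Let $g$ be the polynomial given by Proposition~\ref{p:vanishing}. Choose $\lambda$ with $g(\lambda)\neq0$ for which there is an essential $\lambda$--class $a\in H^{2r}_c(W)$, and let $w$ be as in Definition~\ref{d:essential}. By Lemma~\ref{l:formal}, $f_!a\in H^{2r+q}(M)$ is a $\lambda$--class. Since $q<d$, the proposition gives $wP^rf_!a=0$.

On the other hand, the Riemann--Roch formula for Steenrod powers \cite{AtH} says that
$$P^rf_!a=f_!\Bigl(\sum_{j=0}^r\rho_{r-j}\,P^ja\Bigr),$$
where $\rho_0=1,\rho_1,\dots$ are the classes that describe the action of $P^0,P^1,\dots$ on the Thom class of the stable bundle $f^*TM-TW$. They are polynomials in its Pontryagin classes \cite[Theorem 19.7]{MiSt}, so they are reductions of integral classes. After multiplication by $w$, the terms with $j<r$ become torsion classes of top degree and vanish. Hence
$$\int_MwP^rf_!a=\int_Wwa^p\neq0,$$
a contradiction.
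\end{proof}

\section{Exotic structures and Pontryagin classes}\label{s:exotic}

\subsection{Background}
For a virtual complex bundle $\eta$, let $s_j(\eta)$ be the sum of the $j$th powers of its Chern roots, reduced modulo $p$. This class has degree $2j$, is additive in $\eta$, and satisfies $s_j(\psi^h\eta)=h^js_j(\eta)$ for the Adams operations $\psi^h$. For a real bundle we put $s_j(\xi)=s_j(\xi\otimes\C)$, a polynomial in the Pontryagin classes. If $j$ is even, the real bundle underlying $\eta$ has class $2s_j(\eta)$. We write $\Mo^k$ for the Moore space $S^{k-1}\cup_pe^k$.

\begin{definition}
Let $X$ be a finite complex. A class of positive degree in $H^*(X;\F_p)$ is
\begin{itemize}
\item a {\em bundle class} if it is $s_j(\eta)$ for some virtual complex bundle $\eta$;
\item {\em spherical} if it is a sum of pullbacks of the top class of $S^k$ by maps $X\to S^k$;
\item a {\em Moore class} if it is a sum of pullbacks of the top class of $\Mo^k$ by maps $X\to\Mo^k$.
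\end{itemize}
\end{definition}

\begin{remark}\label{r:products}
In each degree, the classes of each kind form a subspace that is preserved by pullback. A generator of the reduced $K$--theory of $S^{2j}$ has $s_j$ equal to $\pm j!$ times the top class, and $s_j(\eta\otimes\eta')=\sum_i\binom jis_i(\eta)s_{j-i}(\eta')$. So, in even degrees below $2p$, spherical classes and products of spherical classes with bundle classes are bundle classes. Since $S^l\wedge\Mo^k=\Mo^{k+l}$, the product of a spherical class and a Moore class is a Moore class.
\end{remark}

\begin{lemma}\label{l:normal}
Let $X$ be a closed connected oriented smooth manifold of dimension at least $5$. For each even $j$ with $0<j<p-1$, let $z_j$ be a bundle class of degree $2j$. Then there are a closed connected oriented smooth manifold $N$ and a degree one map $f:N\to X$ with $s_j(TN)=f^*z_j$ for all these $j$.
\end{lemma}

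\begin{proof}
Fix one such $j$ and write $z_j-s_j(TX)=s_j(\eta)$. The virtual bundle
$$\eta'=-\sum_{h=1}^{p-1}h^{p-1-j}\psi^h\eta$$
has $s_j(\eta')=s_j(\eta)$, and $s_i(\eta')=0$ for the other $i$ with $0<i<p-1$. Let $h>0$ be a primitive root modulo $p$. By the Adams conjecture \cite{Quillen}, for large $e$ the real bundle underlying $h^e(\psi^h-1)\eta'$ is stably fiber homotopy trivial. Its class $s_j$ is $2h^e(h^j-1)s_j(\eta)$, and the coefficient is a unit modulo $p$.

Adding multiples of these bundles, we obtain a stably fiber homotopy trivial bundle $\xi$ with $s_j(TX\oplus\xi)=z_j$ for all our $j$. Transversality applied to a fiber homotopy trivialization gives a degree one normal map $f:N\to X$, with $TN$ stably isomorphic to $f^*(TX\oplus\xi)$. Surgery on $0$--spheres makes $N$ connected.
\end{proof}

\subsection{Milnor's bundles}
Let $\Top/O$ be the homotopy fiber of $BO\to B\Top$; it is connected. A map $\varphi:X\to\Top/O$ has an underlying stable vector bundle $\xi_\varphi$, and the bundles that arise in this way are those that are stably trivial as topological bundles.

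\begin{theorem}[Kirby--Siebenmann {\cite[Essay IV]{KiSi}}]\label{t:smoothing}
Let $L$ be a smooth manifold without boundary of dimension at least $5$, and let $\varphi:L\to\Top/O$ be a map. Then the topological manifold $L$ has a smoothing whose tangent bundle is stably isomorphic to $TL\oplus\xi_\varphi$.
\end{theorem}

\begin{definition}
An integer $j$ is {\em exotic} for $p$ if it is even, $4\leq j\leq p-3$, and $2^{j-1}\equiv1\pmod p$.
\end{definition}

The next lemma is essentially Milnor's example \cite[Section 9]{Milnor}.

\begin{lemma}\label{l:milnor}
Let $j$ be exotic and let $z$ be a Moore class of degree $2j$ on $X$. Then there is a stable vector bundle $\xi$ over $X$, topologically trivial, with $s_j(\xi)=z$ and $s_i(\xi)=0$ for all other $i>0$.
\end{lemma}

\begin{proof}
It suffices to treat the top class of $\Mo^{2j}$. The stable homotopy groups of spheres have no $p$--torsion in degrees below $2p-3$, so $\pi_{2j}(B\Top)_{(p)}\cong\pi_{2j}(G/\Top)_{(p)}\cong\Z_{(p)}$. The cokernel of $\pi_{2j}(BO)\to\pi_{2j}(B\Top)$ is the group of homotopy $(2j-1)$--spheres. Its order is divisible by $2^{j-1}-1$ \cite{KM}, hence by $p$. So every element of $\pi_{2j}(BO)$ becomes divisible by $p$ in $\pi_{2j}(B\Top)$, and its pullback by the collapse $\Mo^{2j}\to S^{2j}$ is topologically trivial.

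Apply this to the real bundle underlying a generator of the reduced $K$--theory of $S^{2j}$. Its class $s_j$ is $\pm2\cdot j!$ times the top class, and $j<p$. A multiple of its pullback is as required.
\end{proof}

\begin{lemma}\label{l:primes}
There are primes $p$ with arbitrarily many exotic integers larger than $(p+3)/2$.
\end{lemma}

\begin{proof}
Let $m$ be a large prime. The largest abelian subfield of the splitting field of $X^m-2$ is $\Q(e^{2\pi i/m})$, so that splitting field is linearly disjoint from $\Q(e^{2\pi i/8})$. By Chebotarev's theorem, some prime $p\equiv7\pmod 8$ splits completely in it. Then $p\equiv1\pmod m$, and $2$ is both a square and an $m$th power modulo $p$. Thus $\ell=(p-1)/2m$ is odd and $2^\ell\equiv1\pmod p$; in particular $\ell\geq3$. The $(m-1)/2$ integers $1+h\ell$, with $h$ odd and $m<h<2m$, are exotic and exceed $(p+3)/2$.
\end{proof}

\section{The basic block}\label{s:block}

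\begin{notation}
A vector $\kk=(k_1,\dots,k_J)$ of positive integers is {\em admissible} if $k_j\equiv1\pmod p$ for all $j$. A statement holds {\em for large $\kk$} if it holds for all admissible $\kk$ whose entries all exceed some bound. Given an epimorphism $\pi_1(X)\to\Z^J$, we write $X_\kk$ for the covering with group $\prod_j\Z/k_j$. A class on $X$ and its pullback to $X_\kk$ are denoted by the same letter.
\end{notation}

This section constructs the closed manifold from which all the examples are made.

\begin{proposition}\label{p:block}
Let $J=3(p-1)$. There are a closed connected oriented smooth manifold $Z$ of dimension $3p+3$, an epimorphism $\pi_1(Z)\to\Z^J$, and bundle classes $\beta',\gamma'$ of degree $p+3$ on $Z$, with the following property. For each $\lambda\in\K$ and for large $\kk$, there are Moore classes $\beta'',\gamma''$ of degree $p+3$ on $Z_\kk$ and a class $a\in H^2(Z_\kk)$ such that $\beta=\beta'+\beta''$ and $\gamma=\gamma'+\gamma''$ satisfy
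\begin{enumerate}
\item $\beta a=\lambda\gamma a$;
\item $\int_{Z_\kk}\gamma a^p\neq0$;
\item $\gamma^2=0$, and $\gamma a$ is a torsion class.
\end{enumerate}
\end{proposition}

Note that $\beta$ and $\gamma$ have coefficients in $\F_p$, although $\lambda$ can have arbitrarily large degree over $\F_p$.

\subsection{An identity between polynomials}
Consider variables $x$, $y$ and $z_{j,i}$, where $1\leq j\leq J$ and $i\in\Z/k_j$. Let $\cP_l$ be the $\F_p$--span of the monomials of degree $l$ that contain, for each $j$, at most one factor $z_{j,i}$. If $\alpha$ assigns an element of $\K$ to each variable, let $\partial_\alpha=\sum_z\alpha(z)\,\partial/\partial z$, the sum being over all the variables.

\begin{lemma}\label{l:algebra}
Let $\lambda\in\K$, and suppose that $k_j\geq[\F_p(\lambda):\F_p]$ for all $j$. Then there are an assignment $\alpha$ with $\alpha(y)=1$ and polynomials $A,B\in\cP_p$ such that
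$$\alpha(x)\,x^{p-1}+\partial_\alpha A=\lambda\,(y^{p-1}+\partial_\alpha B).$$
\end{lemma}

\begin{proof}
Let $F=\F_p(\lambda)$, and let $\mu\in F$ satisfy $\mu^p=\lambda$. Regard $F$ as a vector space over $\F_p$. The field embeddings $\sigma:F\to\K$ extend to a basis of linear forms on $F\otimes\K$. Let $\sigma_0$ be the inclusion, and let $\epsilon\in F\otimes\K$ be the vector on which $\sigma_0$ is $1$ and the other $\sigma$ vanish. We work with polynomials in $x$, $y$ and several vector variables ranging over $F$. Let $\partial$ be the derivative in the direction whose $x$--component is $\mu$, whose $y$--component is $1$, and whose component in every vector variable is $\epsilon$.

{\em Step 1: one vector variable $z$.} The symmetric polynomial
$$w(X_1,\dots,X_l)=\frac1p\Bigl(\bigl(\textstyle\sum X_i\bigr)^p-\sum X_i^p\Bigr)$$
has integer coefficients, and its $j$th partial derivative is $(\sum X_i)^{p-1}-X_j^{p-1}$. Put $X_\sigma=\sigma(\mu)\sigma(z)$ and $T=\sum_\sigma X_\sigma$. The Frobenius automorphism, acting on coefficients, permutes the linear forms $X_\sigma$. Hence
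$$A=w(x,T-x)-w\bigl((X_\sigma)_\sigma\bigr)$$
has coefficients in $\F_p$. We have $\partial x=\partial T=\partial X_{\sigma_0}=\mu$, while $\partial X_\sigma=0$ for $\sigma\neq\sigma_0$. So
$$\partial A=\mu(T^{p-1}-x^{p-1})-\mu(T^{p-1}-X_{\sigma_0}^{p-1}),$$
that is, $\mu x^{p-1}+\partial A=\lambda\,\sigma_0(z)^{p-1}$. The same construction with $y$ and $1$ in place of $x$ and $\mu$ gives $B$ with $y^{p-1}+\partial B=\sigma_0(z)^{p-1}$. Thus
\begin{equation}\label{e:identity}
\mu x^{p-1}+\partial A=\lambda(y^{p-1}+\partial B).
\end{equation}

{\em Step 2: lowering the degrees.} Introduce two more vector variables $z',z''$. For each term $l_1(z)\cdots l_p(z)$ of $A$ or $B$ of degree $p$ in $z$, where the $l_i$ are linear forms over $\F_p$, subtract
$$l_1(z-z')\,l_2(z-z'')\cdots l_p(z-z'').$$
This polynomial is killed by $\partial$, so \eqref{e:identity} is preserved. Now $A$ and $B$ have degree at most $p-1$ in each of $z,z',z''$.

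{\em Step 3: polarization.} Replace $z$ by $p-1$ vector variables $z_1,\dots,z_{p-1}$, sending a product $l_1(z)\cdots l_h(z)$ of $h\leq p-1$ linear forms to the average of $l_1(z_{\tau(1)})\cdots l_h(z_{\tau(h)})$ over all permutations $\tau$ of $\{1,\dots,p-1\}$. This operation is defined over $\F_p$, commutes with $\partial$, and fixes the polynomials that do not involve $z$. So it preserves \eqref{e:identity}. Treat $z'$ and $z''$ in the same way.

We obtain polynomials of degree at most one in each of $J=3(p-1)$ vector variables. Use $[F:\F_p]$ of the $z_{j,i}$ as the coordinates of the $j$th vector variable, and assign the value $0$ to the remaining ones. Then $A,B\in\cP_p$, and $\partial=\partial_\alpha$ for an assignment with $\alpha(x)=\mu$ and $\alpha(y)=1$.
\end{proof}

\subsection{Construction of the block}
Let $\Pi=(S^2)^{p-1}$.

\begin{lemma}\label{l:complement}
There are a complex line bundle $E$ over $\Pi$, whose degree on each factor is $1$ modulo $p$, and a real bundle $\nu$ of rank $p$ such that $E\oplus\nu$ is trivial.
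\end{lemma}

\begin{proof}
We need a lift of the classifying map $\Pi\to\C P^\infty$ to the Grassmannian of oriented $2$--planes in $\R^{p+2}$. The homotopy fiber is the unit tangent bundle of the even dimensional sphere $S^{p+1}$. It is simply connected and has the $\Z[1/2]$--homology of $S^{2p+1}$, so its homotopy groups in degrees up to $2p$ are finite $2$--groups.

Start with the line bundle of degree one on each factor. A product of cellular maps of degree $2^{p-1}$ on the factors of $\Pi$ multiplies the cellular cochains of positive degree by even integers, so one of its iterates kills any given obstruction cocycle. After finitely many such pullbacks the lift exists, and the degrees are still $1$ modulo $p$.
\end{proof}

We use the letters $x,y,z_1,\dots,z_J$, and we only consider words in which no $z_j$ is repeated. We now define finitely many compact $3p$--manifolds, called {\em cores}. The interior of each core contains a closed $2p$--manifold, its {\em cycle}. The cycle contains some copies of $\Pi$, the {\em ports}, whose sphere factors are marked with letters.

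\begin{itemize}
\item Let $D$ be the $2$--sphere bundle of $E\oplus\R$ over $\Pi$, and let $\Pi\subset D$ be the section with normal bundle $E$. The core $C_x$ is the disc bundle of the pullback of $\nu$ to $D$. Its cycle is $D$, and its only port is $\Pi$, with every factor marked $x$. The core $C_y$ is a second copy, marked with $y$.
\item Let $V$ be a smooth regular neighborhood of $\Mo^3=S^2\cup_pe^3$ in $\R^{p+2}$. For each word of length $p$ we take a core $V\times(S^2)^{p-1}$. Its cycle is $S^2\times(S^2)^{p-1}$, with factors marked by the letters of the word. It has $p$ ports, obtained by replacing one factor by a point.
\end{itemize}

Every port has trivial normal bundle in its core. A {\em piece} is the product of a core with the disc $D^3$. Given two ports, possibly equal, and a bijection between their factors, we can join them by a {\em tube} $\Pi\times D^{p+4}\times[0,1]$. Each end of the tube is attached to the boundary of a piece, along the product of a tubular neighborhood of the port and a small disc in $\partial D^3$. Using disjoint small discs we can attach any finite number of tubes, and we choose the framings so that the orientations of the pieces extend.

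Let $e_1,\dots,e_J$ be the basis of $\Z^J$. For every ordered pair of ports and every letter preserving bijection between their factors, attach one tube of {\em weight} $0$, and one tube of weight $e_j$ for each $j$ such that $z_j$ does not occur in these ports. This gives a compact oriented manifold $R$ of dimension $3p+3$. It is connected, since any word can be turned into $x\cdots x$ one letter at a time. The weights define a homomorphism $\pi_1(R)\to\Z^J$, and the tubes from the port of $C_x$ to itself show that it is onto.

Let $Z$ be the double of $R$. The retraction $Z\to R$ gives an epimorphism $\pi_1(Z)\to\Z^J$, and $Z_\kk$ is the double of $R_\kk$. Let $\beta',\gamma'\in H^{p+3}(Z;\F_p)$ be the Poincar\'e duals of the cycles of $C_x$ and $C_y$.

\begin{lemma}\label{l:classes}
The classes $\beta'$ and $\gamma'$ are bundle classes. In $Z_\kk$, the Poincar\'e dual of the cycle of any one lifted core $V\times(S^2)^{p-1}$ is a Moore class.
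\end{lemma}

\begin{proof}
The normal bundle of $D$ in $Z$ is the pullback of $\nu\oplus\R^3$. It is stably complex and of even rank $p+3$, so it has a Thom class $\eta$ in $K$--theory. For $j=(p+3)/2<p$, the class $s_j(\eta)$ is $\pm j!$ times the cohomology Thom class, as one sees on a fiber. This proves the first assertion.

By Alexander duality, the closure $U$ of the complement of $V\times D^3$ in $S^{p+5}$ has reduced integral homology $\Z/p$, concentrated in degree $p+1$. It is simply connected, so it is homotopy equivalent to $\Mo^{p+2}$. The connecting map
$$(V\times D^3)/\partial(V\times D^3)=S^{p+5}/U\longrightarrow\Sigma U\simeq\Mo^{p+3}$$
is an isomorphism on $H^{p+3}(\,\cdot\,;\F_p)$, and this group of the source is generated by the dual of $S^2\subset V$. Compose it with the collapse of $Z_\kk$ onto the piece modulo its boundary and with the projection along $(S^2)^{p-1}$.
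\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:block}]
The covering $R_\kk$ contains one copy of each piece for each $h\in\prod\Z/k_j$. A tube of weight $e$ joins the copy $h$ of its first port to the copy $h+e$ of its second port. In the copy $h$, we refine the mark $z_j$ to the variable $z_{j,h_j}$. By the choice of the weights, all tubes respect these variables.

Thus each port of $R_\kk$ determines a monomial in $\cP_{p-1}$, each cycle $(S^2)^p$ determines a monomial in $\cP_p$, and all the monomials occur. Two ports with the same monomial are joined by a chain of tubes: first change the coordinates $h_j$ whose letters do not occur, using tubes of weight $e_j$ from a port of $R$ to itself, and then use a tube of weight $0$. So there is a linear map
$$\iota:\cP_{p-1}\otimes\K\longrightarrow H_{2p-2}(R_\kk;\K)$$
that sends each monomial to the class of any port carrying it.

Every port has finite order in integral homology. Indeed, follow its word by the letter $x$. The port is then homologous to $S^2\times(S^2)^{p-2}\times\{\mathrm{pt}\}$ in a core $V\times(S^2)^{p-1}$ with that longer word, and $S^2$ has order $p$ in $H_2(V;\Z)$.

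Take $\alpha$, $A$ and $B$ from Lemma~\ref{l:algebra}. On each core $V\times(S^2)^{p-1}$ there is a class of degree two whose value on each sphere factor is the value of $\alpha$ on its variable. On each copy of $C_x$ take $\alpha(x)$ times the class dual to $\Pi$ in $D$. Its restriction to $\Pi$ is $\alpha(x)c_1(E)$, which has value $\alpha(x)$ on each factor. Do the same for $C_y$. These classes agree on the two ends of every tube, so by the Mayer--Vietoris sequence they extend to a class $a\in H^2(R_\kk)$. We pull it back to the double $Z_\kk$.

For each monomial of $A$ choose a cycle carrying it, and let $\beta''$ be dual to the linear combination of these cycles with the coefficients of $A$. Define $\gamma''$ in the same way from $B$. These are Moore classes by Lemma~\ref{l:classes}.

The cap product of $a$ with a cycle carrying the monomial $\mathfrak n$ is $\iota(\partial_\alpha\mathfrak n)$. Its cap product with the cycle of any copy of $C_x$ is $\alpha(x)\iota(x^{p-1})$, and the number of these copies is $\prod k_j\equiv1\pmod p$. The same applies to $C_y$. Consequently $\beta a$ and $\gamma a$ are Poincar\'e dual to
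$$\iota\bigl(\alpha(x)x^{p-1}+\partial_\alpha A\bigr)\qquad\text{and}\qquad\iota\bigl(y^{p-1}+\partial_\alpha B\bigr)$$
respectively. This proves (1), and shows that $\gamma a$ is a torsion class.

For $\Phi\in\cP_{p-1}\otimes\K$ we have $\langle a^{p-1},\iota(\Phi)\rangle=(p-1)!\,\Phi(\alpha)$. Euler's identity gives $(\partial_\alpha B)(\alpha)=pB(\alpha)=0$. So $\int\gamma a^p=(p-1)!\neq0$, which is (2).

Finally, $\gamma$ is dual to a combination of cycles lying over the centers of the discs $D^3$. Moving them in the $D^3$ direction makes them disjoint from their original positions, so $\gamma^2=0$.
\end{proof}

\section{The exotic nonleaves}\label{s:nonleaves}

\begin{notation}\label{n:choices}
Fix $q\geq2$ and put $d=q+4$. By Lemma~\ref{l:primes}, we can choose $p$ with $2d+1$ exotic integers larger than $(p+3)/2$, which we name
$$b_d<\dots<b_1<c_1<\dots<c_d<c_0 .$$
The differences $c_i-b_i$ are even, distinct and smaller than $(p+3)/2$. None of them equals $2$, since $4\not\equiv1\pmod p$. We shall apply Theorem~\ref{t:criterion} to the classes
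$$u_i=s_{b_i}\,s_{c_i-b_i},\qquad v_i=s_{c_i},\qquad 1\leq i\leq d,$$
of degree $m_i=2c_i$. The index $c_0$ will only serve to tell smoothings apart. Set
$$n(q)=2(p-1)\sum_{i=1}^d(c_i+p),\qquad r=d(p-1).$$
Given $n\geq n(q)$, write $n=n(q)+4l+\varepsilon$ with $l\geq0$ and $0\leq\varepsilon\leq3$.
\end{notation}

\subsection{Exotic smoothings of finite coverings}

\begin{proposition}\label{p:closed}
There are a closed connected oriented smooth manifold $N$ of dimension $n-\varepsilon$, with $s_{c_0}(TN)=0$, and an epimorphism $\pi_1(N)\to\Z^{rJ}$ with the following property. For each $\lambda\in\K^d$ and for large $\kk$, there is a topologically trivial stable bundle $\xi$ over $N_\kk$, with $s_{c_0}(\xi)=0$, such that $N_\kk$ has an essential $\lambda$--class of degree $2r$ for the bundle $TN_\kk\oplus\xi$.
\end{proposition}

\begin{proof}
Let
$$X=\C P^{2l}\times\prod_{i=1}^d\bigl(S^{2(c_i-b_i)}\times S^{2b_i-p-3}\times Z\bigr)^{p-1}.$$
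It has dimension $n-\varepsilon$, and its $r$ factors $Z$ give an epimorphism $\pi_1(X)\to\Z^{rJ}$. Let $h$ be the hyperplane class of $\C P^{2l}$. In the $i$th group of factors, let $\sigma_i$ be the sum of the top classes of the $p-1$ spheres of the first kind, and $\tau_i$ the sum for the spheres of the second kind. Let $\beta_i'$ and $\gamma_i'$ be the sums of the classes $\beta'$ and $\gamma'$ of the $p-1$ copies of $Z$.

By Remark~\ref{r:products} and Lemma~\ref{l:normal}, there is a degree one map $N\to X$ such that the following classes of $TN$ are the pullbacks of the indicated classes of $X$:
$$s_2=h^2,\qquad s_{c_0}=0,\qquad s_{c_i-b_i}=\sigma_i,\qquad s_{b_i}=\tau_i\beta'_i,\qquad s_{c_i}=\sigma_i\tau_i\gamma'_i .$$
A map of degree one is surjective on fundamental groups, so we obtain an epimorphism $\pi_1(N)\to\Z^{rJ}$ and degree one maps $N_\kk\to X_\kk$.

Given $\lambda$ and a large $\kk$, apply Proposition~\ref{p:block} with parameter $\lambda_i$ to each copy of $Z$ in the $i$th group. Let $\beta_i'',\gamma_i'',\beta_i,\gamma_i$ be the sums of the corresponding classes over that group, and let $a_i$ be the product of its $p-1$ classes $a$. The products $\tau_i\beta_i''$ and $\sigma_i\tau_i\gamma_i''$ are Moore classes of degrees $2b_i$ and $2c_i$. By Lemma~\ref{l:milnor}, they are the classes $s_{b_i}$ and $s_{c_i}$ of a topologically trivial bundle over $X_\kk$ whose other classes $s_j$ vanish. Let $\xi$ be its pullback to $N_\kk$. For the bundle $TN_\kk\oplus\xi$ we then have
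$$u_i=\sigma_i\tau_i\beta_i,\qquad v_i=\sigma_i\tau_i\gamma_i .$$
By Proposition~\ref{p:block}(1), $u_ia_i=\lambda_iv_ia_i$. So $\mathbf a=a_1\cdots a_d$ is a $\lambda$--class of degree $2r$, by Lemma~\ref{l:formal}.

To see that it is essential, take $w=s_2^l\,(v_1\cdots v_d)^{p-1}$. We can compute on $X_\kk$. Each of $\sigma_i,\tau_i,\gamma_i$ is a sum of $p-1$ classes of square zero, so its $(p-1)$st power is $(p-1)!$ times their product. Thus, up to a unit, $w$ is the product of the top classes of $\C P^{2l}$ and of all the spheres with the $r$ classes $\gamma$ of the blocks.

By the Cartan formula, $wP^j\mathbf a$ is a sum of products in which $j$ of the blocks contribute $\gamma a^p$ and the other $r-j$ contribute $\gamma P^0a=P^0(\gamma a)$. By Proposition~\ref{p:block}(2) and (3), a contribution of the first kind is a nonzero multiple of the integral top class of its block, and one of the second kind is a torsion class. So $\int w\,\mathbf a^p\neq0$, and $wP^j\mathbf a$ is a torsion class for $j<r$.
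\end{proof}

\subsection{Open nonleaves}
Since $\K[t_1,\dots,t_d]$ is countable, we can fix a sequence $\lambda^1,\lambda^2,\dots$ in $\K^d$ such that each nonzero polynomial vanishes at only finitely many terms. To do so, enumerate these polynomials and choose $\lambda^i$ outside the zeros of the first $i$ of them. Every subsequence is then Zariski dense. We call $\kk$ {\em $i$--large} if it is admissible and the conclusion of Proposition~\ref{p:closed} holds for $\lambda^i$ and $\kk$.

Let $Q$ be the double of a regular neighborhood of $\Mo^{2c_0}$ in $\R^{n-\varepsilon}$. It is closed, simply connected and stably parallelizable, and it retracts onto $\Mo^{2c_0}$. Put
$$\widehat N=N\,\#\,Q\,\#\,(S^1\times S^{n-\varepsilon-1})\,\#\,(S^1\times S^{n-\varepsilon-1}).$$
Let $N^\circ$ and $Q^\circ$ be the disjoint open subsets of $\widehat N$ given by $N$ and $Q$ minus a closed ball. The preimage $N_\kk^\circ$ of $N^\circ$ in $N_\kk$ is the complement of finitely many disjoint closed balls.

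\begin{definition}[The family $\cL$]\label{d:family}
Let $\cL$ be the family of connected covering spaces $L$ of $\widehat N$ with the following properties:
\begin{itemize}
\item the preimage of $N^\circ$ has distinct components $U_1,U_2,\dots$ such that $U_i\cong N_{\kk(i)}^\circ$ for some $i$--large $\kk(i)$;
\item the space of ends of $L$ contains a Cantor set.
\end{itemize}
\end{definition}

\begin{theorem}\label{t:nonleaves}
Every $L\in\cL$ has a continuum of smoothings $W$ that are not $(q+3)$--bounded and whose products $W\times T^\varepsilon$ with the $\varepsilon$--dimensional torus are pairwise non--diffeomorphic.
\end{theorem}

\begin{proof}
Let $\Omega$ be a closed set of ends of $L$. Since $\widehat N$ is compact, every neighborhood of an end contains a lift of $Q^\circ$. So we can choose a family of lifts of $Q^\circ$ that accumulates exactly on the ends in $\Omega$.

For each $i$, Proposition~\ref{p:closed} gives a map $N_{\kk(i)}\to\Top/O$. Lemma~\ref{l:milnor} gives a map $Q\to\Top/O$ whose bundle has $s_{c_0}\neq0$. After homotopies, all these maps are equal to the base point near the deleted balls. Use them on the sets $U_i$ and on the chosen lifts of $Q^\circ$, which form a locally finite family, and extend by the base point. We get a map $\varphi:L\to\Top/O$. Let $W_\Omega$ be the smoothing given by Theorem~\ref{t:smoothing}. On $U_i$, its stable tangent bundle agrees with the bundle $TN_{\kk(i)}\oplus\xi$ of Proposition~\ref{p:closed}.

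We claim that $W_\Omega$ has an essential $\lambda^i$--class for every $i$. The cohomology sheaves of $Y_{\lambda^i}$ are constant, and they vanish in degrees above $\sum_j(2c_j-1)$. This number is less than $2r$, because $c_j\leq p-3$. Hence a ball has no cohomology of degree $2r$ with coefficients in $Y_{\lambda^i}$, and the map
$$H^{2r}_c(U_i;Y_{\lambda^i})\longrightarrow H^{2r}(N_{\kk(i)};Y_{\lambda^i})$$
is onto. So the essential class of $N_{\kk(i)}$ comes from a $\lambda^i$--class of $U_i$. The latter is essential, because $H^j_c(U_i;\Z)\to H^j(N_{\kk(i)};\Z)$ is an isomorphism for $j\geq2$, and likewise with coefficients in $\K$. Its extension by zero to $W_\Omega$ is again an essential $\lambda^i$--class. This proves the claim. By Theorem~\ref{t:criterion}, $W_\Omega$ is not $(d-1)$--bounded, and $d-1=q+3$.

The class $s_{c_0}$ vanishes on $T\widehat N$, hence on $TL$. Therefore $s_{c_0}(TW_\Omega)$ is nonzero on each chosen lift of $Q^\circ$, and zero on every open set disjoint from these lifts. Thus $\Omega$ is the set of those ends of $W_\Omega$ all of whose neighborhoods have $s_{c_0}\neq0$. The same description holds for $W_\Omega\times T^\varepsilon$, so its diffeomorphism type determines the homeomorphism type of $\Omega$. A Cantor set has a continuum of pairwise non--homeomorphic closed subsets \cite{Reichbach}, which completes the proof.
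\end{proof}

\section{Realization in codimension two}\label{s:realization}

It remains to find a member of $\cL$ that is a leaf. Here we use that the coverings $N_\kk$ are abelian and that the entries of $\kk$ can be increased independently.

\begin{lemma}\label{l:rotations}
Let $\Delta$ be an open disc in the plane, $o\in\Delta$, and let $m$ and $k_0$ be positive integers. There is a smooth compactly supported action of $\Z^m$ on $\Delta$ in which the stabilizer of $o$ is $\prod_jk_j\Z$, with $\kk$ admissible and all $k_j\geq k_0$. The generators can be taken arbitrarily $C^\infty$--close to the identity.
\end{lemma}

\begin{proof}
We construct commuting diffeomorphisms $f_1,\dots,f_m$ in turn. At each stage we keep a disc $U$ around $o$ on which the $f_j^{k_j}$ already constructed are the identity, and whose translates, indexed by the product of the corresponding groups $\Z/k_j$, are pairwise disjoint. At the start, $U=\Delta$.

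To construct $f_j$, choose a vector field compactly supported in $U$ whose orbits through the points near $o$ are closed, with minimal period one. A rigid rotation about a nearby point, cut off by a bump function, will do. Transport the field to the translates of $U$ and extend it by zero. The result is invariant under $f_1,\dots,f_{j-1}$. Let $f_j$ be its flow at time $1/k_j$, with $k_j\equiv1\pmod p$ as large as we please. Then replace $U$ by a sufficiently small disc around $o$.
\end{proof}

\begin{proposition}\label{p:realization}
There is a $C^\infty$ codimension two foliation of an $S^2$--bundle over $\widehat N$ with a leaf in $\cL$. There is also a $C^\infty$ codimension two foliation of an $S^2$--bundle over $N$ which has, for each $i$, a leaf $N_{\kk(i)}$ with $\kk(i)$ $i$--large.
\end{proposition}

\begin{proof}
Let $g_1,g_2$ freely generate a Schottky group $G$ of M\"obius transformations of $S^2$. Choose a disc $\Delta$ whose closure has pairwise disjoint $G$--translates, and a point $o\in\Delta$. The discs $g_1^i\Delta$, $i\geq1$, converge to a point, and we fix a chart containing their closures and this point.

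Let $\Z^{rJ}$ act on $g_1^i\Delta$ as in Lemma~\ref{l:rotations}, so that the stabilizer of $g_1^io$ is given by an $i$--large vector $\kk(i)$ and the generators are within $2^{-i}$ of the identity in the $C^i$ norm. Extend by the identity outside these discs. By the estimates, this is an action of $\Z^{rJ}$ on $S^2$ by $C^\infty$ diffeomorphisms. In its suspension over $N$, the leaf through $g_1^io$ is $N_{\kk(i)}$. This is the second assertion.

Together with $G$ we obtain an action of $\Z^{rJ}*G$, which is a quotient of $\pi_1(\widehat N)$. In the suspension over $\widehat N$, the leaf $L$ through $o$ is the covering of $\widehat N$ whose fiber is the orbit of $o$. The components of the preimage of $N^\circ$ correspond to the $\Z^{rJ}$--orbits in that fiber, and the orbit of $g_1^io$ gives a component $N^\circ_{\kk(i)}$.

Now consider the points $go$, where $g\in G$ is a reduced word whose rightmost letter is $g_2$. They are fixed by $\Z^{rJ}$. In the Schreier graph of the orbit they therefore span, apart from loops, a rooted ternary tree, which is joined to the rest of the graph only by the edge from $o$ to $g_2o$. The ends of this tree give a Cantor set of ends of $L$. So $L\in\cL$.
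\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $L\in\cL$ be the leaf given by Proposition~\ref{p:realization}. Multiplying the ambient manifold and all the leaves by $T^\varepsilon$, we get a $C^\infty$ codimension two foliation of a closed $(n+2)$--manifold with the leaf $L\times T^\varepsilon$. Theorem~\ref{t:nonleaves} gives a continuum of pairwise non--diffeomorphic smoothings $W\times T^\varepsilon$ of this leaf. If one of them were a leaf of a $C^{1,0}$ foliation of codimension at most $q$ on a compact manifold, it would be $q$--bounded. Restricting to $W\times\{\mathrm{pt}\}$, we would find that $W$ is $(q+\varepsilon)$--bounded, contrary to Theorem~\ref{t:nonleaves}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:compact}]
By Proposition~\ref{p:realization}, the manifolds $L_i=N_{\kk(i)}\times T^\varepsilon$ are leaves of one $C^\infty$ codimension two foliation of a closed manifold. By Proposition~\ref{p:closed} and Theorem~\ref{t:smoothing}, $N_{\kk(i)}$ has a smoothing $N_i'$ with an essential $\lambda^i$--class. Put $L'_i=N'_i\times T^\varepsilon$. If infinitely many $L_i'$ were diffeomorphic to leaves of one $C^{1,0}$ foliation of codimension at most $q$ on a compact manifold, the disjoint union of the corresponding $N_i'$ would be $(q+3)$--bounded. This contradicts Theorem~\ref{t:criterion}, since every subsequence of $(\lambda^i)$ is Zariski dense.
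\end{proof}

\begin{remark}\label{r:limits}
If only one dimension is wanted, we can take $l=\varepsilon=0$ and $d=q+1$, and $c_0$ can be any exotic integer different from the other indices. For $q=2$ the prime $p=601$, which divides $2^{25}-1$, then suffices, with
$$(b_3,b_2,b_1,c_1,c_2,c_3)=(326,376,426,476,526,576),\qquad c_0=26 .$$
The resulting exotic nonleaves of codimension two have dimension $4\,057\,200$. Our method says nothing about small dimensions, and in particular nothing about exotic $4$--manifolds in codimension two.

Every manifold is $q$--bounded for large $q$, because its tangent bundle is induced from a Grassmannian. So Theorem~\ref{t:criterion} cannot exclude all codimensions for a single manifold. We also leave open whether the leaf in Theorem~\ref{t:main} can be chosen simply connected, or in a foliation of codimension one.
\end{remark}

\end{document}
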